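\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hur}{\mathcal{H}}
\newcommand{\hH}{\widehat{H}}
\title{Hurwitz spaces of triple covers and totally real extensions with Galois group $PSL_n(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $n\ge 2$, the group $PSL_n(2)$ is the Galois group of a regular extension of $\Q(t)$ with totally real specializations. More generally, complex conjugation may be prescribed to be any element of order at most two. The extensions come from the mod $2$ cohomology of three explicit $PSL_3(2)$-covers, twisted by triple covers of the line which vary in a Hurwitz space.
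\end{abstract}

\section{Introduction}

Kl\"uners and Malle \cite{KM} ask whether every finite group occurs as a Galois group over $\Q$ with complex conjugation in any prescribed class of elements of order at most $2$. The totally real case is hard to reach by rigidity, because covers with three branch points almost never have totally real fibers \cite[Chapter I.10]{MM}. For simple groups of Lie type, progress has mostly come from computations with one group at a time.

K\"onig \cite{Ko} computed polynomials over $\Q(t)$ with groups $PSL_5(2)$, $PSL_3(4)$, $PGL_3(4)$ and $P\Gamma L_3(4)$. He also found totally real polynomials for several groups, including $PSL_3(3)$ and $PGL_2(11)$, but his $PSL_5(2)$-family has no totally real fibers. Later totally real examples have groups $PSp_6(2)$ \cite{BKW}, and $PSL_2(13)$ and $PSL_2(19)$ \cite{Ka}.

Linear groups of unbounded rank have been realized by braid action and middle convolution, see \cite{Vo,DR}. Among the recent results, Dettweiler and Reiter \cite{DR2} obtain $SL_n(q)$ regularly for odd $q>3$ and $n>8\varphi(q-1)+11$, and Nesterov \cite{Ne} obtains further series of groups $PSL_n(q)$ over $\Q$. These constructions use non-trivial characters with values in $\F_q^\times$, so they do not apply to $q=2$. They also do not address totally real fields.

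We settle the question for the whole series $PSL_n(2)=GL_n(\F_2)$.

\begin{theorem}\label{main}
Let $n\ge2$, and let $c\in PSL_n(2)$ satisfy $c^2=1$. Then there are a $\Q$-regular Galois extension $E|\Q(t)$ with group $PSL_n(2)$ and a non-empty open interval $I\subset\R$ such that, in the specialization of $E$ at any rational point of $I$, complex conjugation is conjugate to $c$. In particular, $PSL_n(2)$ is the Galois group of infinitely many totally real number fields.
\end{theorem}

To our knowledge, the totally real case is new for all $n\ge5$.

We start from a fixed local system $W$ with monodromy group $PSL_3(2)$. We tensor it with the rank $2$ local system of a triple cover of $\PP^1$ with $r$ simple branch points, and take parabolic cohomology. A set $X$ of branch points is shared by the two factors, and the result has dimension $n=3r-\Delta$. Table \ref{overview} lists the six families which we need. Its notation is explained in Sections \ref{seeds} and \ref{families}.

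\begin{table}[ht]
\centering
\begin{tabular}{cccccc}
$n\bmod 6$ & smallest $n$ & $W$ & $X$ & $\Delta$ & $p$\\ \hline
0&6&$W_4$&$\{t_0,\infty\}$&6&$p_2$\\
1&7&$W_5$&$\{t_0,\infty\}$&5&$t_1$\\
2&8&$W_6$&$\{-1,1\}$&4&$0$\\
3&9&$W_5$&$\{t_0,p_1,p_2,\infty\}$&9&$t_1$\\
4&4&$W_4$&$\{t_0,p_1,\infty\}$&8&$p_2$\\
5&5&$W_5$&$\{t_0,p_1,\infty\}$&7&$t_1$
\end{tabular}
\caption{The families used for $n\ge4$}\label{overview}
\end{table}

After some background, we construct the systems $W$ in Section \ref{seeds} and the Hurwitz spaces in Section \ref{families}. The Galois group is determined in Section \ref{group}, and complex conjugation in Section \ref{real}.

\section{Theoretical background}

\subsection{Real covers}\label{realcovers}
Consider a cover of $\PP^1$ over $\R$ whose branch points $x_1,\dots,x_m$ are real and cyclically ordered. Join them to a base point in the upper half plane by the standard paths inside that half plane. Complex conjugation in the fibers over $(x_i,x_{i+1})$ then gives a permutation $c_i$ with $c_i^2=1$, and the branch cycle at $x_i$ is $c_{i-1}c_i$. Conversely, every cyclic sequence of permutations $c_i$ with $c_i^2=1$ arises from a real cover in this way. See \cite{FD} or \cite[Theorem I.10.3]{MM}.

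\subsection{Parabolic cohomology}
Let $\Sigma\subset\PP^1(\C)$ be finite, let $j$ be the inclusion of its complement, and put $\pi=\pi_1(\PP^1\setminus\Sigma)$. A \emph{distinguished system} is a set of generators $g_x$ ($x\in\Sigma$) of $\pi$ with product $1$, given by disjoint paths to the points of $\Sigma$. Let $\rho:\pi\to GL(M)$ be a non-trivial irreducible representation over $\F_2$, regarded as a local system. We use the following facts about $V(M)=H^1(\PP^1,j_*M)$, see \cite{DW}.

The space $V(M)$ consists of the classes of cocycles $u:\pi\to M$ with $u(g_x)\in(\rho(g_x)+1)M$ for all $x$. It is dual to $V(M^*)$, and
\begin{equation}\label{dim}
\dim V(M)=\sum_{x\in\Sigma}\operatorname{codim}M^{g_x}-2\dim M.
\end{equation}
Suppose that $(\Sigma,M)$ varies in an algebraic family over a $\Q$-variety, with no points of $\Sigma$ colliding. Then the spaces $V(M)$ are the stalks of an \'etale local system on that variety. Its geometric monodromy is given by the action of braids on cocycles.

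\subsection{Complex conjugation in characteristic two}
For an $\F_2$-space $N$ with an automorphism $c$ satisfying $c^2=1$, let $\hH(N)=\ker(c+1)/\operatorname{im}(c+1)$ be its Tate cohomology. Its dimension is $\dim N-2\operatorname{rank}(c+1)$, and so determines the conjugacy class of $c$ in $GL(N)$. In particular, $c=1$ if and only if $\dim\hH(N)=\dim N$.

Assume that $M$ is defined over $\R$ and that $\Sigma$ is real. For each interval $I$ of $\PP^1(\R)\setminus\Sigma$, write $M_I$ for $M$ with the complex conjugation belonging to $I$. The two conjugations next to $x\in\Sigma$ agree on $M^{g_x}$. The inclusions of $M^{g_x}$ into the two adjacent $M_I$ therefore induce a map
\[\partial:\bigoplus_x\hH(M^{g_x})\longrightarrow\bigoplus_I\hH(M_I).\]
The next lemma is a form of Smith theory, as used for maximal real curves.

\begin{lemma}\label{smith}
For complex conjugation on $V(M)$ we have $\dim\hH(V(M))=\dim\ker\partial+\dim\operatorname{coker}\partial$.
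\end{lemma}
\begin{proof}
Use the cell decomposition of the sphere given by $\Sigma$, the intervals $I$ and the two half planes. The cochain groups of $j_*M$ are $C^0=\bigoplus M^{g_x}$, $C^1=\bigoplus M_I$ and $C^2=M\oplus M$. The only non-zero cohomology group is $H^1$. Hence there are exact sequences
\[0\to C^0\to Z^1\to V(M)\to0,\qquad 0\to Z^1\to C^1\to C^2\to0.\]
Conjugation interchanges the summands of $C^2$, so $\hH(C^2)=0$ and $\hH(Z^1)=\hH(C^1)$. The periodic long exact sequence of the first sequence now gives the claim.
\end{proof}

\section{Three covers with Galois group $PSL_3(2)$}\label{seeds}

Put $H=PSL_3(2)$. Its involutions form a single class and are transvections on $\F_2^3$.

\subsection{A two-parameter family}
The degree $7$ covers with group $H$ and six branch points were parametrized by Malle \cite{Ma} and Mestre \cite{Me}. We need degenerate members with an inertia group of order $4$. As in \cite{Me}, we recognize the group by a correspondence of bidegree $(3,3)$. For $\mu,\eta\in\Q^\times$ put
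\[\phi(Y)=Y(Y-1)(Y-\mu)(Y-\mu+1)+\eta\Big(2Y^2-\frac{\mu}{Y}+\frac{\mu^2}{2Y(1-Y)}\Big)-\frac{\eta^2}{Y^2}.\]
This function has degree $7$, with poles of orders $4$, $2$ and $1$.

\begin{lemma}
The equation $\phi(Y)=t$ has Galois group $H$, both over $\Q(t)$ and over $\C(t)$.
\end{lemma}
\begin{proof}
Division with remainder shows that, modulo the cubic
\[Y^3-(\mu+1-Z)Y^2+(Z-\mu)\Big(\frac Z2-1+\frac{\eta}{Z}\Big)Y-\frac{\eta(Z-\mu)}{Z},\]
the function $\phi(Y)$ is congruent to
\[-\frac{Z(Z-2)(Z-\mu)(Z+\mu-2)}{4}-\eta\Big(Z^2-\frac{\mu^2}{Z}+\frac{\mu^2}{Z(\mu-Z)}\Big)+\frac{\eta^2\mu^2}{Z^2}+\eta(\mu^2-\mu+2-\eta).\]
The latter has degree $7$ in $Z$. So a subgroup of index at most $7$ in the arithmetic Galois group stabilizes a set of three roots, and this group cannot contain $A_7$. Both Galois groups are transitive and contain an element of order $4$. The only transitive group of degree $7$ with these properties is $H$.
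\end{proof}

If $\mu=\tau(1+C)$ and $\eta=\frac12C(1-C)(\tau-1)^2$, then expanding both sides gives
\begin{equation}\label{fiber}
Y^2(Y-1)\big(\phi(Y)-\phi(C)\big)=(Y-C)\,S(Y)^2R(Y),
\end{equation}
where
\[S=Y^2-\tau Y+\tfrac12(\tau-1)(1-C),\qquad R=Y^2-(2\tau C+1-C)Y-C(\tau-1)^2.\]

\subsection{Branch points and real fibers}
We use two pairs $(\mu,\eta)$. Each comes with several rational solutions $(C,\tau)$, and hence with rational branch points $\phi(C)$.
\begin{center}
\begin{tabular}{c|cr|cr}
&\multicolumn{2}{c|}{$W_4$}&\multicolumn{2}{c}{$W_5$}\\
&\multicolumn{2}{c|}{$\mu=192/49,\ \eta=-225/2401$}&\multicolumn{2}{c}{$\mu=1947/296,\ \eta=-18\cdot65^3/2072^2$}\\ \hline
branch point&$(C,\tau)$&$\phi(C)\approx$&$(C,\tau)$&$\phi(C)\approx$\\ \hline
$t_0$&$(-1/49,\ 4)$&$-4.29$&$(-125/2072,\ 7)$&$-98.03$\\
$t_1$&&&$(52/7,\ 231/296)$&$-50.35$\\
$p_1$&$(2,\ 64/49)$&$3.31$&$(117/37,\ 177/112)$&$39.29$\\
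$p_2$&$(9/7,\ 12/7)$&$3.51$&$(13/8,\ 649/259)$&$42.49$
\end{tabular}
\end{center}
Let $W_4$ and $W_5$ be the rank $3$ local systems over $\Q$ obtained from these covers and the natural module of $H$.

\begin{prop}\label{seed}
The branch points of $W_4$ and $W_5$ are those listed and $\infty$. The inertia groups have order $4$ at $\infty$ and, for $W_4$, at $t_0$. All others have order $2$. Complex conjugation is trivial on $(p_1,p_2)$ and non-trivial on every other interval.
\end{prop}
\begin{proof}
For $W_4$ and $t_0$, the right side of \eqref{fiber} is $(Y+\frac1{49})(Y-\frac37)^4(Y-\frac{25}7)^2$. By \eqref{fiber}, each other listed point contributes at least $2$ to the Riemann--Hurwitz formula, and $\infty$ contributes $4$. In both cases the total is already $12$. This proves the statements on ramification.

Conjugation is non-trivial on both sides of a point with inertia of order $4$, and is non-trivial on at least one side of any branch point. At $p_2$ we have $C>1$ and $\tau>1$. So $S$ and $R$ have negative constant terms, and the fiber is real. The two adjacent conjugations thus lie in the group generated by the two transpositions which make up the branch cycle. They are even permutations and are distinct, so one of them is trivial. This must be the one on $(p_1,p_2)$.

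Only the interval $(t_0,t_1)$ of $W_5$ remains. At $t_1$ the discriminant of $S$ is negative, so conjugation is non-trivial there as well.
\end{proof}

From left to right, we denote the conjugations by $(e,b,1,a)$ for $W_4$ and by $(e,b',b,1,a)$ for $W_5$. The branch cycles are then $(eb,b,a,ae)$ and $(eb',b'b,b,a,ae)$.

Let $W_6$ be the pullback of $W_4$ under $t=t_0+(p_1-t_0)x^2$. It has group $H$ and six real branch points $0,\pm1,\pm\kappa,\infty$ with $\kappa>1$. All inertia groups have order $2$. Conjugation is trivial exactly on $(1,\kappa)$ and $(-\kappa,-1)$.

For each of the three systems, the branch points lie in two disjoint closed intervals on which conjugation is non-trivial. We call these the \emph{blocks}. They are $[t_0,p_1]$ and $[p_2,\infty]$ for $W_4$ and $W_5$. For $W_6$ they are $[-1,1]$ and the interval from $\kappa$ through $\infty$ to $-\kappa$.

In each row of Table \ref{overview}, the set $X$ consists of rational ends of blocks and contains all points with inertia of order $4$. Every end of a block outside $X$ adjoins an interval with trivial conjugation. The point $p$ is a branch point outside $X$.

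\begin{lemma}\label{gen}
In each row of Table \ref{overview} there is $x_0\in X$ such that the branch cycles at $x_0$ and at the branch points outside $X$ generate $H$.
\end{lemma}
\begin{proof}
For $W_6$ this follows from the product relation. For the other two, note that if three transvections generate $H$, then their centers are linearly independent and their axes meet in $0$. Their product then has no non-zero fixed vector, so it has order $7$. It generates $H$ together with any involution.

For $W_4$ we have $H=\langle e,b,a\rangle$. Thus $eba$ has order $7$ and $\langle eb,a\rangle=H$. Take $x_0=t_0$.

For $W_5$, the involutions of the four-group $N=\langle b,b'\rangle$ have a common center or a common axis. Hence $\langle N,a\rangle$ is reducible, and $e\notin N$. The centralizer of $b'$ is dihedral of order $8$ and contains $e$ and $N$, so it is generated by $e$ and $b'b$. Therefore $H=\langle a,e,b'b\rangle$, and as before $\langle ae,b'b\rangle=H$. Take $x_0=\infty$.
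\end{proof}

\section{Data of the Hurwitz families}\label{families}

Fix $n\ge4$ and the corresponding row of Table \ref{overview}. Put $r=(n+\Delta)/3$. This is an even integer with $r\ge4$ and $r>|X|$.

Let $\Hur$ be the Hurwitz space of connected covers $f:Y\to\PP^1$ of degree $3$ with $r$ simple branch points, subject to the following condition: the branch points of $f$ are the points of $X$ and $r-|X|$ further points at which $W$ is unramified. We call the latter the \emph{free} points. These covers have no automorphisms, so $\Hur$ is a fine moduli space over $\Q$. It is finite \'etale over the space of sets of free points \cite{Fu}.

Let $U$ be the rank $2$ local system attached to $f$ by $S_3=GL_2(\F_2)$. A transposition $h$ acts on $U$ as $\xi\mapsto\xi+\langle\ell_h,\xi\rangle\ell_h$, where $\langle\,,\rangle$ is the non-zero alternating form. Let $\Sigma$ be the union of the branch loci of $W$ and $f$, and put
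\[M=W\otimes U,\qquad V=V(M).\]
The monodromy group of $M$ is $H\times S_3$, since the two factors have no common non-trivial quotient. It is absolutely irreducible. The spaces $V$ form an \'etale local system on $\Hur$.

At a point of $X$ with monodromy $g\otimes h$, choose a basis $e_1,e_2$ of $U$ which is interchanged by $h$. The space of invariants is
\begin{equation}\label{inv}
\{\,w\otimes e_1+gw\otimes e_2\ :\ g^2w=w\,\}.
\end{equation}
Its codimension is $3$ if $g$ has order $2$, and $4$ if $g$ has order $4$. Two separate branch points would contribute $5$ and $7$ respectively to \eqref{dim}. The codimensions for $W$ alone add up to $6$. So \eqref{dim} gives
\[\dim V=2\cdot6+3r-\Delta-12=n.\]

\begin{prop}\label{hurwitz}
The space $\Hur$ is geometrically irreducible. There is a morphism $P\to\Hur$ over $\Q$, with $P$ smooth and $\Q$-rational, such that
\begin{itemize}
\item[a)] $\pi_1(P(\C))\to\pi_1(\Hur(\C))$ is surjective, and
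\item[b)] every non-empty open subset of $\Hur(\R)$ meets the image of $P(\R)$.
\end{itemize}
\end{prop}
\begin{proof}
By the theorem of L\"uroth and Clebsch (see \cite{Fu}), the braid group is transitive on the connected simple triple covers with a given branch locus. It is generated by the half twists $\sigma$ along a star of arcs from one free point $q$ to the other branch points. On tuples of transpositions in $S_3$ we have $\sigma^3=1$. So $\sigma$ acts like $\sigma^{-2}$, which is realized by moving $q$ alone. This proves irreducibility.

By \cite{Mi}, a triple cover of $\PP^1$ over a field of characteristic zero is the zero locus $Y\subset\PP(\mathcal E)$ of a section $F$ of $\operatorname{Sym}^3\mathcal E\otimes\det\mathcal E^{-1}$. Here $\mathcal E=\mathcal O(d_1)\oplus\mathcal O(d_2)$ with $d_1,d_2>0$ and $d_1+d_2=r/2$. The sections defining a given cover form one orbit of the connected group $\operatorname{Aut}\mathcal E$. The curve $Y$ has self-intersection $3r/2$, and its canonical divisor has degree $r-6$.

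Let $P_{\mathcal E}$ be the variety of tuples $(F,(y_x)_{x\in X})$, where $F$ defines a member of $\Hur$ and $y_x$ is the ramification point above $x$. For fixed points $y_x$, the ramification conditions are $2|X|$ linear conditions on $F$. On a member $Y$, they ask that a section of $\mathcal O_Y(Y)$ vanish on $2\sum y_x$. They are independent, because $H^1(\PP(\mathcal E),\mathcal O)=0$ and
\[3r/2-2|X|>r-6.\]
This inequality holds since $|X|\le4$, and $r\ge6$ when $|X|=4$. So $P_{\mathcal E}$ is open in a vector bundle over an open subset of $(\PP^1)^X$.

The images of the finitely many $P_{\mathcal E}$ cover $\Hur$. Hence one of them, $P$, dominates $\Hur$. Its fibers are irreducible, which gives a). A real point of $\Hur$ in the image of $P$ lifts to $P(\R)$, by the above description over $\R$. Non-empty open subsets of $\Hur(\R)$ are Zariski dense, and b) follows.
\end{proof}

\section{Galois group verification}\label{group}

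We use the following consequence of McLaughlin's theorem \cite{McL}. \emph{An irreducible subgroup of $GL_n(\F_2)$ which is generated by transvections either is the whole group or preserves a non-degenerate alternating form.}

\begin{prop}\label{big}
The geometric monodromy group of $V$ over $\Hur$ is $GL(V)$.
\end{prop}
\begin{proof}
\emph{Step 1: Transvections.} By an \emph{arc} we mean a simple path from the point $p$ of Table \ref{overview} to a free point, with interior disjoint from $\Sigma$. An arc $\gamma$ ending at $q$ gives loops $x$ around $p$ and $y$ around $q$ which are consecutive in a distinguished system. We have
\[\rho(x)=(1+\lambda(\cdot)v)\otimes1,\qquad\rho(y)=1\otimes h,\]
with $v\in W$ and $\lambda\in W^*$ non-zero and $\lambda(v)=0$. We say that $\gamma$ \emph{carries} the transposition $h$, and write $\ell=\ell_h$.

A cocycle $u$ defines an affine action $\rho_u(g)m=\rho(g)m+u(g)$. If $u$ represents a class in $V$, then $u(x)=v\otimes\xi$ and $u(y)=w\otimes\ell$ for some $\xi\in U$ and $w\in W$. The commutator of $\rho_u(x)$ and $\rho_u(y)$ is the translation by $\theta_\gamma(u)\,v\otimes\ell$, where
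\begin{equation}\label{theta}
\theta_\gamma(u)=\lambda(w)+\langle\ell,\xi\rangle.
\end{equation}
Let $\delta_\gamma$ be the cocycle with value $v\otimes\ell$ on $x$ and $y$, and $0$ on the other generators. These other generators still map onto both $H$ and $S_3$, hence onto $H\times S_3$. They have no common non-zero fixed vector, so $\delta_\gamma\neq0$ in $V$.

Moving $q$ along $\gamma$, around $p$ and back is a closed loop in $\Hur$, because $f$ is unramified at $p$. It conjugates $x$ and $y$ by their product and fixes the other generators. So it acts on $V$ as
\[T_\gamma(u)=u+\theta_\gamma(u)\delta_\gamma,\qquad\text{where }\theta_\gamma(\delta_\gamma)=0.\]
Let $G$ be the group generated by all $T_\gamma$. We show that $G=GL(V)$. Since $\Hur$ is connected, we may change $f$ within $\Hur$ whenever convenient.

\medskip
\emph{Step 2: $G$ fixes no non-zero vector of $V$ or $V^*$.} The argument is modeled on the product theorem for complements of plane curves \cite{OS}. Let $u$ be fixed by $G$. Then $\rho_u(x)$ and $\rho_u(y)$ commute for the pair $(x,y)$ of every arc.

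Choose a distinguished system $(x,g_1,\dots,g_m,y)$ with $x$ around $p$ and $y$ around a free point. For a word $\beta$ in the $g_j$ without inverses, put $y_\beta=\beta y\beta^{-1}$. The pure braid which twists the points belonging to $g_k$ and $y$ around each other acts by
\[\alpha_k:\quad x\mapsto x,\qquad y\mapsto y_{g_k},\qquad g_j\mapsto\epsilon_jg_j\epsilon_j^{-1}.\]
Here $\epsilon_j=1$ for $j<k$, $\epsilon_k=y_{g_k}$, and $\epsilon_j=y_{g_k}y^{-1}$ for $j>k$.

Let $\mathcal S$ be the set of homomorphisms $\rho_u\circ\alpha$, with $\alpha$ a product of $\alpha_k$'s. We claim that $\psi(x)$ commutes with $\psi(y_\beta)$ for all $\psi\in\mathcal S$ and all $\beta$. For the empty word this is the hypothesis on $u$. Suppose that it holds for words of length at most $L$, and let $\beta$ have length $L$. Substituting the formulas above gives
\[\alpha_k(y_\beta)=z\,y_{\beta g_k}\,z^{-1},\]
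where $z$ lies in the group generated by the $y_{\beta'}$ with $\beta'$ of length at most $L$. The induction hypothesis, applied to $\psi\circ\alpha_k$ and to $\psi$, shows that $\psi(x)$ commutes with $\psi(y_{\beta g_k})$. This proves the claim.

The group $\rho_u(\pi)$ is finite. So the claim shows that the normal closures $N_x$ of $\rho_u(x)$ and $N_y$ of $\rho_u(y)$ commute. Their linear parts are $H\times1$ and $1\times S_3$. An element of $N_y$ whose linear part has order $3$ has a unique fixed point in $M$. This point is fixed by $N_x$, and it is the only fixed point of $N_x$, as $M^{H}=0$. By normality it is fixed by $\rho_u(\pi)$. Thus $u$ is a coboundary.

The same proof with $W^*$ in place of $W$ applies to $V^*$.

\medskip
\emph{Step 3: A copy of $W$.} By Lemma \ref{gen} there is a disc $D$ on which $W$ has monodromy $H$, and which meets the branch locus of $W$ exactly in $x_0$ and the points outside $X$. Choose $f$ with exactly one free point $q$ in $D$, and with the same transposition $h$ at $q$ and $x_0$. This is possible since $r\ge4$. Then $W\otimes\ell_h$ is stable under $\pi_1(D\setminus\Sigma)$.

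Take the base point near $q$ and consider the arcs $\gamma\subset D$, with their data $v_\gamma,\lambda_\gamma$. Every transvection in $H$ has the form $1+\lambda_\gamma(\cdot)v_\gamma$. Indeed, $W$ is unramified at $q$, and the self-crossings of any path from $p$ to $q$ in $D$ can be pushed off its end $q$. On $\pi_1(D\setminus\Sigma)$ the cocycle $\delta_{\gamma'}$ takes values in $W\otimes\ell_h$. Hence \eqref{theta} gives
\[\theta_\gamma(\delta_{\gamma'})=\lambda_\gamma(v_{\gamma'})\qquad(\gamma,\gamma'\subset D).\]

This has two consequences. First, the span of these $\delta_\gamma$, modulo the common kernel of these $\theta_\gamma$, is a copy of $W$ on which the $T_\gamma$ generate $H$. So some $T_\gamma$ acts non-trivially on a composition factor of the $G$-module $V$ of dimension at least $3$. Second, there are arcs with $\theta_\gamma(\delta_{\gamma'})=1$ and $\theta_{\gamma'}(\delta_\gamma)=0$. So $G$ preserves no non-degenerate alternating form, since such a form would satisfy $\theta_\gamma=(\delta_\gamma,\cdot)$ for both arcs.

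\medskip
\emph{Step 4: $V$ has only one non-trivial composition factor.} Each $T_\gamma$ acts non-trivially on at most one factor of a composition series.

Assume first that there are at least two free points. Call two arcs \emph{linked} if they meet only in $p$ and carry different transpositions $h,h'$, measured in the stalk of $U$ at $p$. Then \eqref{theta} gives
\[\theta_\gamma(\delta_{\gamma'})=\theta_{\gamma'}(\delta_\gamma)=\langle\ell_h,\ell_{h'}\rangle=1.\]
Thus $T_\gamma T_{\gamma'}$ has order $3$, and both transvections act non-trivially on the same factor. It suffices to connect any two arcs by a chain of links.

Fix distinct free points $q,q'$. Any two arcs to $q$ are isotopic in the sphere marked only at $p,q,q'$. So they are related by a sequence of moves across single points $z\neq q'$ of $\Sigma$. Let $\gamma,\gamma'$ differ by one such move, so that they bound a disc containing only $z$. Let $D'$ be the complementary disc. We find an arc to $q'$ in $D'$ which is linked to both.

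If $f$ has monodromy $S_3$ on $D'$, then the arcs to $q'$ in $D'$ carry all three transpositions. (Twist $q'$ around a point with a different transposition.) One of them will do. Otherwise all branch points of $f$ in $D'$ carry one transposition $s$. Their number cannot be $r-1$, since the product relation would make $f$ disconnected. So it is the even number $r-2$. Then $\gamma$, $\gamma'$ and $z$ carry the same transposition, which differs from $s$ because $f$ is connected. Any arc to $q'$ in $D'$ will do. As $q,q'$ were arbitrary, all arcs are connected by links.

Now assume that $q$ is the only free point, so that $n\in\{4,5\}$. We show that all $T_\gamma$ are conjugate under the normalizer of $G$ in $GL(V)$. By Step 3, every non-trivial factor then has dimension at least $3$, and there is room for only one.

A pure mapping class of $(\PP^1,\Sigma)$ which preserves $W$ and $f$ acts on $V$ and permutes the $T_\gamma$. Given two arcs, a motion of $q$ takes the second to the first, $\gamma$. It preserves $W$ and replaces $f$ by some cover $f'$. We need a mapping class which fixes $\gamma$, preserves $W$ and takes $f'$ to $f$.

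Contract $\gamma$ to $p$. Then $f$ and $f'$ are among the four connected simple triple covers branched over $X\cup\{p\}$. Consider a curve which separates these four points into two pairs. Its Dehn twist fixes the cover with trivial monodromy along the curve, and permutes the other three cyclically. If the monodromy of $W$ along the curve has order $k$ prime to $3$, then the $k$-th power of the twist preserves $W$ and is still a $3$-cycle. We use the curves around the standard paths to the following pairs.
\begin{itemize}
\item For $W_5$, take $\{t_0,t_1\}$ and $\{t_1,p_1\}$. The monodromies $eb$ and $b'$ lie in the centralizer of $b'$, which is a $2$-group.
\item For $W_4$, take $\{t_0,p_1\}$ and $\{t_0,p_2\}$. The monodromies $e$ and $eba$ have orders $2$ and $7$.
\end{itemize}
A connected cover cannot have the same transposition at three of its four branch points. So the two $3$-cycles have different fixed points and generate a transitive group, as required.

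\medskip
\emph{Step 5: Conclusion.} By Step 2, all simple submodules and all simple quotients of $V$ are non-trivial. A reducible $V$ would therefore have two non-trivial composition factors, contrary to Step 4. So $G$ is irreducible. McLaughlin's theorem and Step 3 give $G=GL(V)$.
\end{proof}

\section{Totally real extensions and other signatures}\label{real}

\subsection{Local contributions}
Consider a real member $f$ of $\Hur$ whose branch points are all real. There are $r/2$ disjoint closed intervals over which $f$ has only real preimages. We call them \emph{windows}, and the intervals between them \emph{gaps}. Each gap is labeled by its complex conjugation, which is a transposition. A window is \emph{even} if its two neighboring gaps have the same label, and \emph{odd} otherwise. By Section \ref{realcovers}, we may prescribe the windows and their parities freely, provided that at least two are odd and that the set of ends is an admissible branch locus.

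Over a gap, $U$ is a free module for conjugation, so the groups $\hH$ in Lemma \ref{smith} vanish there. Hence $\partial$ is a direct sum of maps $\partial_J$, one for each window $J$, and
\begin{equation}\label{sum}
\dim\hH(V)=\sum_Jd(J),\qquad d(J)=\dim\ker\partial_J+\dim\operatorname{coker}\partial_J.
\end{equation}
Inside a window, conjugation on $M$ is $c_W\otimes1$, where $c_W$ is the conjugation on $W$. The groups $\hH$ have the following dimensions.
\begin{center}
\begin{tabular}{l|cc}
&$c_W=1$&$c_W\neq1$\\ \hline
open interval&6&2\\
free end&3&1\\
end in $X$, inertia of order $2$&3&1\\
end in $X$, inertia of order $4$&--&0 or 2\\
branch point of $W$ in the interior of $J$&4&0 or 4
\end{tabular}
\end{center}
In the last row, the first column applies if $c_W=1$ on one side of the point. To obtain the table, note that the invariants are $W\otimes\ell_h$ at a free end, and a plane in $W$ tensored with $U$ at an interior point. At an end in $X$ they are given by \eqref{inv}, with conjugation acting as $w\mapsto c_Ww$. On a plane, conjugation is either trivial or has $\hH=0$.

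\subsection{Totally real fibers}
\begin{prop}\label{tr}
There is a real point of $\Hur$ at which complex conjugation acts trivially on $V$.
\end{prop}
\begin{proof}
Each block $B$ gives a \emph{main} window $J$ as follows. Keep the ends of $B$ which lie in $X$. Extend $B$ slightly beyond each other end, up to a free point. Let $l(J)$ be the number of extended ends. Make the two main windows odd. Place $k=r/2-2$ even \emph{extra} windows between them, in an interval where $c_W=1$.

For an extra window, $\partial_J$ is the sum map from two copies of $W\otimes\ell_h$ to $M$. So $d(J)=6$.

For a main window consider $\chi=\dim\ker\partial_J-\dim\operatorname{coker}\partial_J$. Suppose first that no end is extended. If $B$ has two branch points, then their inertia groups have orders $2$ and $4$, and
\[\chi=1-2+(0\text{ or }2)=\pm1.\]
Otherwise $B$ has three branch points with inertia of order $2$, and
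\[\chi=1-2+(0\text{ or }4)-2+1=\pm2.\]
Write $\chi_B=|\chi|$. Extending an end $x$ to a free point $q$ replaces a summand $1$ by $4-6+3$, so it does not change $\chi$.

Each extension contributes to both the kernel and the cokernel. Let $1+\lambda(\cdot)v$ be the branch cycle of $W$ at $x$. It is also the conjugation on the adjacent interval of $B$. Let $h$ be the label at $q$. The vector $v\otimes\ell_h$ is invariant at both $x$ and $q$, and its class in $\hH$ on the adjacent interval of $B$ is zero. So it gives an element of $\ker\partial_J$ supported on $\{x,q\}$. Dually, the functional $\lambda\otimes\langle\ell_h,\cdot\rangle$ on $M_{(x,q)}$ vanishes on the invariants at both $x$ and $q$. So it gives a non-zero functional on $\operatorname{coker}\partial_J$. Kernel and cokernel thus have dimension at least $l(J)$, and
\begin{equation}\label{mainwindow}
d(J)\ge\chi_B+2l(J).
\end{equation}

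Let $s$ be the sum of the two numbers $\chi_B$. It is $2$, $3$ and $4$ for $W_4$, $W_5$ and $W_6$ respectively. The total number of extended ends is $l=4-|X|$. In every row of Table \ref{overview} we have $s+2l=12-\Delta$. Therefore \eqref{sum} gives
\[\dim\hH(V)\ge s+2l+6k=3r-\Delta=n.\qedhere\]
\end{proof}

\subsection{The remaining classes of complex conjugation}
\begin{prop}\label{sign}
For every $d$ with $0\le d\le n$ and $d\equiv n\pmod2$, there is a real point of $\Hur$ with $\dim\hH(V)=d$.
\end{prop}
\begin{proof}
The bounds in the previous proof add up to $\dim V$, so \eqref{mainwindow} is an equality. That count is topological, and it remains valid if further ends of blocks are added to $X$. We record three more local computations.
\begin{itemize}
\item[(i)] Let $x$ be an end of a block $B$ which adjoins an interval with $c_W=1$. An end of a main window at $x\in X$ and a free end just inside $B$ contribute the same line $\hH(W)\otimes\ell_h$ to $\partial_J$. So moving an extended end to a free point just inside $B$ lowers $d(J)$ by $2$. Moving an end there from $x\in X$ leaves $d(J)$ unchanged.
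\item[(ii)] Let $J$ be a window with $c_W=1$ and at most one end in $X$. Then $d(J)$ is twice the dimension of the intersection of the invariants at its two ends. By \eqref{inv}, it is $0$ if $J$ is odd, and $4$ if $J$ is even with one end in $X$.
\item[(iii)] An even window with free ends inside an interval with $c_W\neq1$ has $d(J)=2$.
\end{itemize}

Start from the configuration of Proposition \ref{tr}. By (ii), each extra window can be made to contribute $0$ instead of $6$. If $l=2$, this and (i) give all values $s\le d\le n$.

If $l\le1$, then $p_1\in X$. One extra window can also be made to contribute $2$, by moving it into $(-\infty,t_0)$. It can be made to contribute $4$ as well: move the end $p_1$ of the main window inside its block, and let the extra window start at $p_1$. Again we obtain all values $s\le d\le n$.

For the values $d<s$ we make all windows odd. For $W_6$, we get $d=2$ by using $[-1,1]$ and otherwise only windows as in (ii). We get $d=0$ by using only windows as in (ii).

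For $W_4$ and $W_5$, use $J=[-\infty,t_0]$ and otherwise windows as in (ii) inside $[p_1,p_2]$. There are enough of them, since $r\ge6$ if both $p_i$ lie in $X$. It remains to show that $d(J)=0$ for $W_4$ and $d(J)=1$ for $W_5$.

On $J$ we have $c_W=e$. Consider an end with branch cycle $g$ of order $4$, and let $e'$ be the conjugation on its other side. Exactly one of $e,e'$ has its center in the axis of the other. If the center of $e'$ lies in the axis of $e$, then $g^2$ and $e$ have the same axis, and $g$ moves the center of $e$. By \eqref{inv}, the group $\hH$ at this end then has dimension $2$ and maps isomorphically to $\hH(M_J)$. In the other case $e$ acts non-trivially on the axis of $g^2$, and the group vanishes.

For $W_4$, each case occurs at exactly one end. Otherwise $\langle e,b,a\rangle$ would stabilize the axis or the center of $e$. So $d(J)=0$. For $W_5$, the one-dimensional group at $t_0$ injects into $\hH(M_J)$, and both cases give $d(J)=1$.
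\end{proof}

\subsection{Proof of Theorem \ref{main}}
For $n=2$ use the polynomial $Y^3-3Y-t$. For $n=3$ use Proposition \ref{seed}. Now let $n\ge4$.

By Propositions \ref{hurwitz} and \ref{big}, the pullback of $V$ to $P$ has geometric monodromy group $GL_n(\F_2)$. The arithmetic monodromy group cannot be larger. Since $P$ is rational, we obtain a geometrically connected Galois cover with group $GL_n(\F_2)$ of an open subset of an affine space over $\Q$.

The class of complex conjugation is locally constant on real points. By Propositions \ref{tr}, \ref{sign} and \ref{hurwitz}b), it is the class of $c$ on a non-empty open set $\Omega$ of real points of this affine space. By Bertini's theorem, the cover remains geometrically connected over all lines in a Zariski dense open set of lines. The lines meeting $\Omega$ form a non-empty open set in the real topology. So some line defined over $\Q$ has both properties, and restriction to it gives $E|\Q(t)$ and $I$.

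The last assertion follows from Hilbert's irreducibility theorem, since Hilbert subsets of $\Q$ are dense in $\R$ and $E|\Q(t)$ is regular. \qed

\section{Concluding remarks and applications}

Applying Theorem \ref{main} to the action on non-zero vectors determines the possible signatures.

\begin{cor}
Let $n\ge2$ and $n/2\le k\le n$. There are infinitely many number fields of degree $2^n-1$ with exactly $2^k-1$ real embeddings whose Galois closure has group $PSL_n(2)$.
\end{cor}

For $n=5$ the Hurwitz space is a rational curve, and we can name the extension. Take $\phi,t_0,p_1,p_2$ from the data of $W_5$.

\begin{cor}
The $2$-division field over $\Q(s)$ of the Jacobian of the smooth projective curve given by
\[\phi(Y)=t_0+(p_1-t_0)\,\frac{u^2(su+1-2s)}{(2-s)u-1}\]
contains a regular $PSL_5(2)$-extension of $\Q(s)$. Its specializations at rational $s$ with $1<s\le1.002$ are totally real.
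\end{cor}
\begin{proof}
The cubic function of $u$ in the fraction has critical values $0,1,\infty$ and $\lambda=(2s-1)^3/(s(2-s)^3)$. As $\lambda$ has degree $4$ in $s$, the $s$-line is birational to $\Hur$. In the given range we have
\[1<\lambda<1.02<\frac{p_2-t_0}{p_1-t_0},\]
and small positive values of the cubic have three real preimages. This is the configuration of Proposition \ref{tr}.

The module $M$ is a composition factor of the permutation module $\F_2^7\otimes\F_2^3$. So $V$ is a composition factor of the mod $2$ cohomology $H^1_c$ of the curve with the fibers over $\Sigma$ removed. The removed points lie in Galois orbits of length at most $21$, whereas $31$ divides $|PSL_5(2)|$. Hence $V$ occurs in $H^1$ of the complete curve.
\end{proof}

We have not computed the coefficients of a degree $31$ polynomial for this extension. We also do not obtain the analog of Theorem \ref{main} for $PSL_n(q)$ with $q>2$. For even $q$, the first obstacle is to find local systems over $\F_q$, defined over $\Q$, with the real structure of Section \ref{seeds}. For odd $q$, Lemma \ref{smith} gives no information.

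\end{document}
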